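# Presentations of the quantum $K$-rings of all flag manifolds, and Whitney relations in classical types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present the torus-equivariant quantum $K$-ring of every flag manifold $G/P$ by explicit generators and relations, over the integers and without completion. The relations are traces of a product of $2\times2$ matrices, one for each simple root, twisted by a diagram automorphism when $G$ is not simply laced. From them we derive quantum $K$-theoretic Whitney relations for symplectic and orthogonal partial flag manifolds, and a Whitney-type presentation for all partial flag manifolds of type $C$. The proof compares two Poisson-commutative deformations of the representation ring of $G$.

## 1. Introduction

Fix a simply connected simple complex algebraic group $G$, a maximal torus $T$, and a flag manifold $X=G/P_J$. Here $J$ is a subset of the set $I=\{1,\dots,n\}$ of Dynkin nodes, and $P_\emptyset=B$. The ring $QK_T(X)$ of Givental [Gi] and Lee [Lee] has a product $\star$ which deforms the tensor product and depends on Novikov variables $Q_i$, $i\notin J$. The undeformed ring is $R(T)\otimes_{R(G)}R(P_J)$, so it has one defining relation for each fundamental representation of $G$. The problem is to find the quantum corrections to these relations.

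For classical groups it is convenient to use the classes $\lambda_y(\mathcal E)=\sum_j y^j[\wedge^j\mathcal E]$, which are multiplicative in short exact sequences. Quantum versions of this multiplicativity are called *$QK$-Whitney relations*.

In type $A$, Givental and Lee [GL] connected the problem with the difference Toda lattice, and Maeno, Naito and Sagaki [MaNS] proved a presentation for $G/B$. Whitney relations for partial flag manifolds of type $A$ were conjectured by Gu, Mihalcea, Sharpe, Xu, Zhang and Zou [G1] and proved by Huq-Kuruvilla [HK]; see also [G2, AHMOX]. For $G/B$ of type $C$, Kouno and Naito [KN] gave a Borel-type presentation, and Kouno [Ko] gave Whitney relations and a Whitney-type presentation. The Lagrangian Grassmannian is studied through the affine Grassmannian in [IKNY].

For general $G$, links with Toda systems were established in [BFM, BF, Ka3]. Recently Brahma, Huang, Ikeda, Kouno and Yamaguchi [BHIKY] found an explicit relation in $QK_T(G/B)$ for each minuscule fundamental weight. These form a complete set only in type $A$, and there are none in types $E_8,F_4,G_2$.

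We determine all the relations, for every $G$ and every $J$. Let $(\widetilde G,\sigma)$ be the simply laced group with diagram automorphism described in §2.3; it is $(G,\mathrm{id})$ when $G$ is simply laced. It comes with root homomorphisms $\phi_i:SL_2\to\widetilde G$ for $i\in I$, and a module $\widetilde V(\lambda)$ for each dominant weight $\lambda$ of $G$. Set

$$
H_\lambda=\operatorname{tr}\left(\phi_1(g_1)\cdots\phi_n(g_n)\,\sigma\ \middle|\ \widetilde V(\lambda)\right),\qquad 
g_i=\begin{pmatrix}a_i&a_id_i-1\\1&d_i\end{pmatrix}.
\tag{1.1}
$$

Let $\chi_\lambda\in R(T)$ be the irreducible character of $G$ with highest weight $\lambda$. Let $QK_T^{\rm pol}(X)$ be the subring of $QK_T(X)$ of elements polynomial in the $Q_i$.

**Theorem 1** (= Theorem 3.2). *For all $G$ and $J$ there is an isomorphism of $R(T)$-algebras*

$$
\frac{R(T)[a_i,d_i\mid i\in I]}{\big(a_j\ (j\in J),\ \ H_{\varpi_i}-\chi_{\varpi_i}\ (i\in I)\big)}\ \xrightarrow{\ \sim\ }\ QK_T^{\rm pol}(G/P_J)
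$$

*with $a_i\mapsto[\mathcal O(-\varpi_i)]$ and $1-a_id_i\mapsto Q_i$ for $i\notin J$.*

Next, let $V$ be a symplectic or orthogonal space of dimension $N$. Let $X$ be the manifold of isotropic flags of dimensions $0=k_0<k_1<\dots<k_m$, let $\mathcal S_k$ be its tautological bundle of rank $k$, and put $r=N-2k_m$. In the symplectic case set $\kappa(y)=(1-y^2)^{-1}$ and $\epsilon=0$. In the orthogonal case set $\kappa(y)=1-y^2$ and $\epsilon=1$, and assume $N\ge7$ and $r\ge3$.

**Theorem 2** (= Theorem 3.4). *(1) For three consecutive members $h<k<l$ of $k_0,\dots,k_m$,*

$$
\lambda_y(\mathcal S_k)\star\lambda_y(\mathcal S_l/\mathcal S_k)=\lambda_y(\mathcal S_l)-y^{l-k}\frac{Q_k}{1-Q_k}\det(\mathcal S_l/\mathcal S_k)\star\big(\lambda_y(\mathcal S_k)-\lambda_y(\mathcal S_h)\big).
\tag{1.2}
$$

*(2) For $h=k_{m-1}$ and $k=k_m$,*

$$
\begin{aligned}
&\lambda_y(\mathcal S_k)\star\lambda_{1/y}(\mathcal S_k)\star\Big(\lambda_y(\mathcal S_k^\perp/\mathcal S_k)-\epsilon Q_k(y^2+y^{r-2})\Big)
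=y^{-k}\det\mathcal S_k\star\lambda_y(V)\\
&\qquad+Q_k\Big(\kappa(y)\,\lambda_y(\mathcal S_k)\star\lambda_{1/y}(\mathcal S_h)+y^r\kappa(1/y)\,\lambda_{1/y}(\mathcal S_k)\star\lambda_y(\mathcal S_h)\Big).
\end{aligned}
\tag{1.3}
$$

**Theorem 3** (= Theorem 3.5). *For every partial flag manifold of type $C$, the relations (1.2) and (1.3) give a presentation of $QK_T(X)$.*

Remark 6.2 recovers the relations of [Ko] for the full symplectic flag manifold. Orthogonal flag manifolds with $r\le2$ lie outside Theorem 2. They are covered by Theorem 1, and Remark 6.3 gives their relation for $\lambda_y(V)$.

The proof of Theorem 1 has three steps. First, the Chevalley formula of Lenart, Naito and Sagaki [LNS] shows that monomials in the $a_i,d_i$ are unitriangular with respect to line bundles. These generators, and the use of weight polytopes to order them, appear in Kato's work [Ka3]. Second, the polynomials representing the $\chi_\lambda$ Poisson commute, and so do the $H_\lambda$. For $\sigma=\mathrm{id}$ the latter are the Coxeter–Toda Hamiltonians of [HKKR]. Third, we prove that at most one Poisson-commutative family has the given extremal terms. As in [AHMOX], we pass to $G/P_J$ by Kato's homomorphism [Ka2].

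Theorem 2 comes from evaluating a characteristic polynomial. Theorem 3 then follows by the Nakayama argument of [G2].

Section 2 fixes notation, and Section 3 states the results precisely. Section 4 computes quantum products of line bundles. Sections 5, 6 and 7 prove the three theorems. Appendix A contains a step needed only for the orthogonal case of Theorem 2.

## 2. Preliminaries

### 2.1. Notation for root systems

We write $\Delta\supset\Delta^+$ for the roots, $W$ for the Weyl group with longest element $w_\circ$, $P\supset P^+$ for the weights and dominant weights, and $Q^\vee$ for the coroot lattice. The symbols $\alpha_i,\varpi_i,s_i,\rho,\rho^\vee$ have their usual meaning. Put $\mu_i=\langle\mu,\alpha_i^\vee\rangle$ for $\mu\in P$, and $Q^\xi=\prod_iQ_i^{\langle\varpi_i,\xi\rangle}$ for $\xi\in Q^\vee$.

Write $\nu\prec\mu$ if $\nu\in\mu+\mathbb Z\Delta$ and $\nu\in\operatorname{Conv}(W\mu)\setminus W\mu$. This is a strict partial order in which every weight has finitely many predecessors. A weight $\mu$ is *minuscule* if $|\langle\mu,\alpha^\vee\rangle|\le1$ for all roots $\alpha$. Such a weight has no predecessor.

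### 2.2. The classical and the quantum $K$-ring

Let $L_\mu=[G\times_B\mathbb C_\mu]=[\mathcal O(-\mu)]$, and let $[\mathcal O^w]$ be the opposite Schubert classes of $G/B$. Their restrictions to the point $eB$ are $e^\mu$ and $\delta_{w,e}$.

Let $\pi:G/B\to X=G/P_J$ be the projection. We have $K_T(X)=R(T)\otimes_{R(G)}K_G(X)$ [Me]. By the Borel–Weil theorem, the classes $\pi_*L_\mu$ with $\mu_j\le0$ for all $j\in J$ form a $\mathbb Z$-basis of $K_G(X)$. For arbitrary $\nu$, Demazure's character formula shows that $\pi_*L_\nu$ involves only basis elements with $\mu\in W\nu$ or $\mu\prec\nu$. Moreover, $\pi_*L_\nu=0$ if $\nu_j=1$ for some $j\in J$.

As a module, $QK_T(X)=K_T(X)[[Q_i\mid i\notin J]]$. The polynomial part $QK_T^{\rm pol}(X)$ is a subring [ACT, Ka1].

**Theorem 2.1** ([Ka2, Theorem A]). *Let $\Pi_J:QK_T^{\rm pol}(G/B)\to QK_T^{\rm pol}(X)$ be the map that applies $\pi_*$ and sets $Q_j=1$ for $j\in J$. Then $\Pi_J$ is a homomorphism of $R(T)$-algebras.*

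Left translation makes $W$ act on $QK_T(G/B)$ by ring automorphisms fixing all $L_\mu$ and $Q_i$ [MiNS]. By localization, a $W$-invariant class is determined by its restriction to $eB$.

### 2.3. Folding

For $G$ of type $B_n,C_n,F_4,G_2$, let $\widetilde G$ be simply connected of type $A_{2n-1},D_{n+1},E_6,D_4$, respectively. Let $\sigma$ be its pinned automorphism of order $2,2,2,3$. In the other types let $(\widetilde G,\sigma)=(G,\mathrm{id})$.

Identify $I$ with the set of $\sigma$-orbits of nodes. Identify $P$ with the lattice of $\sigma$-invariant weights of $\widetilde G$, by $\varpi_i=\sum_{j\in i}\widetilde\varpi_j$. Then $\alpha_i=\sum_{j\in i}\widetilde\alpha_j$ and $W=\widetilde W^\sigma$. Choose one node $\tilde\imath$ in each orbit $i$. Let $\phi_i$ be its root homomorphism, and $e_i,f_i$ its Chevalley generators.

For $\lambda\in P^+$, let $V(\lambda)$ and $\widetilde V(\lambda)$ be the irreducible modules of $G$ and $\widetilde G$. Let $\sigma$ act on $\widetilde V(\lambda)$ so as to fix the highest weight vector. Jantzen's twining formula [J, KLP] states that

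$$
\operatorname{tr}(\sigma\mid\widetilde V(\lambda)_\mu)=\dim V(\lambda)_\mu\qquad(\mu\in P).
\tag{2.1}
$$

A *twisted class function* is a regular function on $\widetilde G$ invariant under $g\mapsto xg\sigma(x)^{-1}$. An example is $\operatorname{tr}(g\sigma\mid\widetilde V(\lambda))$, whose restriction to the maximal torus $\widetilde T$ is $\chi_\lambda$.

A twisted class function is determined by its restriction to $\widetilde T$. Indeed, $1-\operatorname{Ad}(t)\sigma$ is invertible on $\operatorname{Lie}\widetilde G/\operatorname{Lie}\widetilde T$ for generic $t\in\widetilde T$, so the twisted conjugates of $\widetilde T$ are dense.

### 2.4. Classical types

In types $B_n$ $(n\ge3)$, $C_n$ and $D_n$ $(n\ge4)$ we use the Bourbaki coordinates $\varepsilon_i$. Put $n'=n-1$, $n$, $n-2$, respectively. The nodes after $n'$ are the *spin nodes*, and the hypothesis of Theorem 2 says that $k_m\le n'$.

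For $K\subset[1,n]$ put $\varepsilon_K=\sum_{i\in K}\varepsilon_i$. On $G/B$ we have

$$\lambda_y(\mathcal S_l/\mathcal S_k)=\sum_{K\subset[k+1,l]}y^{|K|}L_{\varepsilon_K}.$$

## 3. Presentations of the quantum $K$-ring

### 3.1. The presentation by traces

Let $\mathcal R=\mathbb Z[a_i,d_i\mid i\in I]$ and $Q_i=1-a_id_i$. We regard $\mathcal R$ as a subring of $\mathbb Z[a_i^{\pm1},Q_i]$. For $\mu\in P$ put $a^\mu=\prod_ia_i^{\mu_i}$ and

$$
m_\mu=\prod_{\mu_i>0}a_i^{\mu_i}\prod_{\mu_i<0}d_i^{-\mu_i}=a^\mu\prod_{\mu_i<0}(1-Q_i)^{-\mu_i}.
$$

The $m_\mu$ form a $\mathbb Z[Q]$-basis of $\mathcal R$. We write $\chi_\lambda(a)$ for $\chi_\lambda$ with $e^\mu$ replaced by $a^\mu$.

**Lemma 3.1.** *The trace (1.1) is unchanged if $g_i$ is replaced by any element of $SL_2$ with diagonal entries $a_i,d_i$. We have $H_\lambda|_{Q=0}=\chi_\lambda(a)$ and*

$$
H_\lambda\in\sum_{\mu\in W\lambda}m_\mu+\sum_{\nu\prec\lambda}\mathbb Z[Q]\,m_\nu .
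$$

*Proof.* The factor $\phi_i(g_i)$ changes weights by multiples $k_i\widetilde\alpha_{\tilde\imath}$. A contribution to the trace from the weight $\mu$ therefore requires $\mu-\sigma\mu=\sum_i k_i\widetilde\alpha_{\tilde\imath}$. Averaging over $\sigma$ gives $k_i=0$ for all $i$, and then $\mu\in P$. So only the diagonal blocks of the $\phi_i(g_i)$ on the spaces $\widetilde V(\lambda)_\mu$, $\mu\in P$, contribute.

By the two Gauss decompositions in $SL_2$, this block equals

$$
a_i^{\mu_i}\sum_{k\ge0}(-Q_i)^kf_i^{(k)}e_i^{(k)}=d_i^{-\mu_i}\sum_{k\ge0}(-Q_i)^ke_i^{(k)}f_i^{(k)}.
\tag{3.1}
$$

The divided powers and $\sigma$ preserve the Kostant lattice. Hence $\mu$ contributes an element of $\mathbb Z[Q]m_\mu$, and (2.1) gives its value at $Q=0$.

If $\mu\in W\lambda$, the weight space is a line on which $\sigma$ acts trivially. It is killed by $e_i$ when $\mu_i\ge0$ and by $f_i$ when $\mu_i\le0$, so it contributes $m_\mu$. Every other weight $\mu\in P$ of $\widetilde V(\lambda)$ satisfies $\mu\prec\lambda$, because its dominant $W$-conjugate is $\lambda$ minus a nonempty sum of the $\alpha_i$. ∎

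The class $L_{\varpi_i}$ is invertible in $QK_T(G/B)$. So there is a ring homomorphism

$$
\iota:\mathbb Z[a_i^{\pm1},Q_i]\to QK_T(G/B),\qquad a_i\mapsto L_{\varpi_i},\quad Q_i\mapsto Q_i .
$$

Proposition 4.2 computes $\iota(m_\mu)$, in particular $\iota(d_i)$, and shows that it is polynomial in $Q$.

**Theorem 3.2.** *We have $\iota(H_\lambda)=\chi_\lambda$ for all $\lambda\in P^+$. For every $J\subset I$, the map $\Pi_J\circ\iota$ induces an isomorphism*

$$
(R(T)\otimes\mathcal R)\big/\big(a_j\ (j\in J),\ H_{\varpi_i}-\chi_{\varpi_i}\ (i\in I)\big)\xrightarrow{\sim}QK_T^{\rm pol}(G/P_J).
$$

Extending scalars from $R(T)[Q]$ to $R(T)[[Q]]$ gives a presentation of $QK_T(G/P_J)$.

**Example 3.3.** For minuscule $\lambda$ the relation is $\sum_{\mu\in W\lambda}m_\mu=\chi_\lambda$, which is the theorem of [BHIKY]. For the seven-dimensional representation of $G_2$, formula (3.1) on the adjoint representation of $D_4$ gives

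$$
a_1+d_1a_2+a_1^2d_2+(1-2Q_1+Q_1Q_2)+d_1^2a_2+a_1d_2+d_1=\chi_{\varpi_1}.
$$

### 3.2. Quantum $K$-theoretic Whitney relations

**Theorem 3.4.** *Let $X$ be an isotropic flag manifold of type $B_n$, $C_n$ or $D_n$ with $k_m\le n'$. Then (1.2) and (1.3) hold in $QK_T(X)[y^{\pm1}]$.*

In type $C$ the right side of (1.3) is a Laurent polynomial, since $1-y^2$ divides $y^j-y^{r+2-j}$ for even $r$.

### 3.3. The Whitney-type presentation

Let $X$ be of type $C$. Introduce polynomials in $y$, with constant term $1$ and indeterminate coefficients, standing for

- $\lambda_y(\mathcal S_{k_s})$, of degree $k_s$, for $1\le s\le m$;
- $\lambda_y(\mathcal S_{k_{s+1}}/\mathcal S_{k_s})$, of degree $k_{s+1}-k_s$, for $1\le s<m$;
- $\lambda_y(\mathcal S_{k_m}^\perp/\mathcal S_{k_m})$, palindromic of degree $r$.

Let $R^{\mathsf W}$ be the polynomial ring over $R(T)$ in these coefficients. Let $I_Q^{\mathsf W}\subset R^{\mathsf W}[[Q]]$ be the ideal obtained by equating coefficients of $y$ in (1.2) and (1.3), with each determinant read as a top coefficient.

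**Theorem 3.5.** *The natural map $R^{\mathsf W}[[Q]]/I_Q^{\mathsf W}\to QK_T(X)$ is an isomorphism.*

## 4. Computation of quantum products

### 4.1. The Chevalley formula

The quantum Bruhat graph has an edge $w\to ws_\beta$, labelled by $\beta\in\Delta^+$, in two cases. It is a *Bruhat edge* if $\ell(ws_\beta)=\ell(w)+1$. It is a *quantum edge* if $\ell(ws_\beta)=\ell(w)+1-2\langle\rho,\beta^\vee\rangle$.

Fix $\mu\in P$ and a generic point $p$ with $0<\langle p,\beta^\vee\rangle<1$ for all $\beta\in\Delta^+$. The segment $p+t\mu$, $0\le t\le1$, meets hyperplanes $\langle\,\cdot\,,\beta_j^\vee\rangle=c_j$, with $\beta_j\in\Delta^+$ and $c_j\in\mathbb Z$, at distinct times $0<t_1<t_2<\dots<1$. Let $r_j$ be the corresponding affine reflections. No hyperplane is crossed twice, so the segment defines a reduced $(-\mu)$-chain in the sense of [LNS].

A set $A=\{j_1<\dots<j_s\}$ is *admissible* if the elements $w_i=s_{\beta_{j_1}}\cdots s_{\beta_{j_i}}$ form a path $e=w_0\to\dots\to w_s$ in the graph. It is *closed* if also $w_s=e$. Put $r_A=r_{j_1}\cdots r_{j_s}$. Let $n(A)$ count the $j\in A$ with $\langle\mu,\beta_j^\vee\rangle>0$, and let $\operatorname{down}(A)$ be the sum of the coroots of the quantum edges.

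**Theorem 4.1** ([LNS, Theorem 33], [Ka1]). *In $QK_T(G/B)$,*

$$
\iota(m_\mu)=\sum_{A\text{ admissible}}(-1)^{n(A)}Q^{\operatorname{down}(A)}e^{r_A(\mu)}[\mathcal O^{w_s}].
$$

This is the Chevalley formula for the semi-infinite flag manifold with $\lambda=-\mu$ and $x=e$, transported by Kato's isomorphism. Both results are recalled in [Ko, §4]. The sum over partitions in that formula equals $\prod_{\mu_i<0}(1-Q_i)^{\mu_i}$, and we have moved it to the left side.

### 4.2. Triangularity

**Proposition 4.2.** *We have*

$$
\iota(m_\mu)=\sum_{A\text{ closed}}(-1)^{n(A)}Q^{\operatorname{down}(A)}L_{r_A(\mu)},
$$

*and $r_A(\mu)\prec\mu$ for every nonempty closed $A$. In particular, $\iota(m_\mu)=L_\mu$ for minuscule $\mu$.*

*Proof.* Both sides are $W$-invariant. By Theorem 4.1 they have the same restriction to $eB$, so they are equal.

Put $\tau_0=0$, $\tau_i=t_{j_i}$ and $\tau_{s+1}=1$. Since $r_{j_i}$ fixes $p+\tau_i\mu$, telescoping gives

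$$r_A(p+\mu)-p=\sum_{i=0}^s(\tau_{i+1}-\tau_i)w_i\mu .$$

The linear part of $r_A$ is $w_s=e$. Therefore

$$
r_A(\mu)=\sum_{i=0}^s(\tau_{i+1}-\tau_i)\,w_i\mu .
\tag{4.1}
$$

All the coefficients are positive, and $w_1\mu\ne w_0\mu$ if $A\ne\emptyset$. So $r_A(\mu)$ lies in $\operatorname{Conv}(W\mu)$ and is strictly shorter than $\mu$. It also lies in $\mu+\mathbb Z\Delta$. ∎

**Corollary 4.3.** *The map $\Pi_J\circ\iota$ identifies $\mathcal R/(a_j\mid j\in J)$ with $K_G(X)[Q_i\mid i\notin J]$.*

*Proof.* For $j\in J$ the map kills $a_j$, since $\pi_*L_{\varpi_j}=0$. The quotient is free over $\mathbb Z[Q_i\mid i\notin J]$ on the $m_\mu$ with $\mu_j\le0$ for all $j\in J$. By Proposition 4.2 and §2.2, the images of these elements are unitriangular with respect to the basis $\pi_*L_\mu$. ∎

Taking $J=\emptyset$ and inverting the $a_i$, we see that $\iota$ is injective.

### 4.3. Line bundles in classical types

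In type $C$ the next lemma is due to Kouno [Ko].

**Lemma 4.4.** *(1) If $K\subset[1,n']$, then $\iota(m_{\varepsilon_K})=L_{\varepsilon_K}$.*

*(2) For $K\subset[1,n]$, the class $\iota(m_{-\varepsilon_K})$ is a $\mathbb Z[Q]$-combination of classes $L_{-\varepsilon_{K'}}$. In type $C$ it equals $L_{-\varepsilon_K}$.*

*Proof.* Let $\mu=\pm\varepsilon_K$, and let $p$ tend to $0$ along a generic ray. The order of the crossings stabilizes, and the crossing times tend to $0$, $1/2$ or $1$. A closed path splits accordingly into three parts, $e\rightsquigarrow u\rightsquigarrow v\rightsquigarrow e$. By (4.1), $r_A(\mu)=(u\mu+v\mu)/2$. If the middle part is empty, this weight lies in $W\mu$, and so $A=\emptyset$.

The labels in the middle part are $\varepsilon_i+\varepsilon_j$ with distinct $i,j\in K$, and in type $B$ also $\varepsilon_i$ with $i\in K$. If $\mu=\varepsilon_K$, the labels in the first part have the form $\varepsilon_i-\varepsilon_j$ with $i<j\in K$. If $\mu=-\varepsilon_K$, the same holds for the last part. So $u$, respectively $v$, lies in the symmetric group $\mathfrak S_{\max K}$.

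If $\mu=-\varepsilon_K$, then $v^{-1}u$ is a signed permutation of $K$. Hence $r_A(\mu)=v(v^{-1}u\mu+\mu)/2$ has the form $-\varepsilon_{K'}$.

In type $C$, at either end $w$ of an edge labelled $\varepsilon_i+\varepsilon_j$, the entries $w(i)$ and $w(j)$ have opposite signs [Le, Proposition 5.7]. Neither end lies in $\mathfrak S_n$, so the middle part is empty for both signs of $\mu$.

Finally, consider (1) in types $B$ and $D$. The first middle edge $u\to us_\beta$ would have $u\beta>0$, so it would be a Bruhat edge. The element $us_\beta$ sends one of $\varepsilon_1,\dots,\varepsilon_{n'}$ to a negative coordinate vector, so its reduced words contain $s_n$. Deleting one letter gives a reduced word for $u\in\mathfrak S_{n'}$. Hence $us_\beta\in\mathfrak S_{n'}\times\langle s_n\rangle$. This group permutes $\varepsilon_1,\dots,\varepsilon_{n'}$, a contradiction. ∎

## 5. The proof of the presentation by traces

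### 5.1. A uniqueness statement

Give $\mathbb C[a_i^{\pm1},Q_i]$ the Poisson bracket

$$
\{Q^\xi a^\mu,Q^\eta a^\nu\}=(\langle\mu,\eta\rangle-\langle\nu,\xi\rangle)\,Q^{\xi+\eta}a^{\mu+\nu}.
$$

Equivalently, $\{a_i,d_j\}=-\delta_{ij}Q_i$ and $\{a_i,a_j\}=\{d_i,d_j\}=0$.

**Proposition 5.1.** *There is at most one family $(\Theta_\lambda)_{\lambda\in P^+}$ in $\mathbb C[a_i^{\pm1},Q_i]$ such that*

1. *$\Theta_\lambda|_{Q=0}=\chi_\lambda(a)$;*
2. *$\Theta_\lambda-\sum_{\mu\in W\lambda}m_\mu\in\sum_{\nu\prec\lambda}\mathbb C[Q]a^\nu$;*
3. *$\{\Theta_\lambda,\Theta_{\lambda'}\}=0$ for all $\lambda,\lambda'$.*

*Proof.* In this proof $\chi_\lambda$ means $\chi_\lambda(a)$. Suppose $\Theta\neq\Theta'$ are two such families. Choose a monomial $Q^\xi$ of least degree occurring in some $\Theta_\lambda-\Theta'_\lambda$. For each $\lambda$, let $\delta_\lambda\in\mathbb C[a_i^{\pm1}]$ be its coefficient. By (1), $\xi\ne0$.

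Define $\partial_\xi a^\mu=\langle\mu,\xi\rangle a^\mu$. Subtracting the two instances of (3) and taking the coefficient of $Q^\xi$ gives $\delta_\lambda\,\partial_\xi\chi_{\lambda'}=\delta_{\lambda'}\,\partial_\xi\chi_\lambda$. So there are coprime nonzero Laurent polynomials $u,v$ with

$$
v\,\delta_\lambda=u\,\partial_\xi\chi_\lambda\qquad\text{for all }\lambda\in P^+.
\tag{5.1}
$$

In particular, $v$ divides every $\partial_\xi\chi_\lambda$.

We claim that $v$ divides $1-a^\alpha$ for some root $\alpha$. The determinant of the matrix $(\partial_{\alpha_j^\vee}\chi_{\varpi_i})$ is $W$-anti-invariant with highest term $a^\rho$. It is therefore the Weyl denominator, which is square-free. By Cramer's rule, $v$ divides it.

Suppose $v$ vanishes on a component of $\{a^\alpha=1\}$. At a generic point of this component the determinant has a simple zero, so the matrix has a one-dimensional kernel. This kernel contains $\xi$. It also contains $\alpha^\vee$, because $\partial_{\alpha^\vee}\chi_\lambda$ is anti-invariant under $s_\alpha$ and hence divisible by $1-a^\alpha$. Thus $\alpha^\vee$ is proportional to $\xi$. At most one positive root has this property, which proves the claim.

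Choose $w\in W$ such that $w^{-1}\alpha$ is simple. Define the *width* of a nonzero Laurent polynomial as the difference between the largest and smallest values of $\langle\,\cdot\,,w\rho^\vee\rangle$ on its exponents. Width is additive in products, so $v$ has width at most $1$.

Choose $\lambda\in P^+$ with $\langle w\lambda,\xi\rangle\ne0$ and $\langle ww_\circ\lambda,\xi\rangle\ne0$. Then $\partial_\xi\chi_\lambda$ has width $2\langle\lambda,\rho^\vee\rangle$, and $\delta_\lambda\ne0$ by (5.1). By (2), each exponent $\nu$ of $\delta_\lambda$ satisfies $\nu\prec\lambda$, so

$$|\langle\nu,w\rho^\vee\rangle|\le\langle\lambda,\rho^\vee\rangle-1 .$$

The left side of (5.1) therefore has width at most $2\langle\lambda,\rho^\vee\rangle-1$. The right side has width at least $2\langle\lambda,\rho^\vee\rangle$. This is a contradiction. ∎

### 5.2. Two commutative families

**Lemma 5.2.** *The polynomials $H_\lambda$ Poisson commute.*

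*Proof.* We use the usual Poisson–Lie argument (cf. [HKKR]), with a twist. Let

$$\mathbf r=\tfrac12\sum_{\alpha>0}(e_\alpha\otimes f_\alpha-f_\alpha\otimes e_\alpha),$$

where $\alpha$ runs over the positive roots of $\widetilde G$ and $[e_\alpha,f_\alpha]=\alpha^\vee$. Since $\widetilde G$ is simply laced, the $e_\alpha$ and $f_\alpha$ are dual bases for one invariant form. In particular, $\mathbf r$ is $\sigma$-invariant.

Let $\mathbf r^R$ and $\mathbf r^L$ be the right and left translates of $\mathbf r$. The bivector $\mathbf r^R-\mathbf r^L$ is the standard Poisson structure on $\widetilde G$, and multiplication is a Poisson map.

The sum of the terms of $\mathbf r$ with $\alpha\ne\widetilde\alpha_{\tilde\imath}$ is invariant under $\phi_i(SL_2)$. So every $\phi_i$ is Poisson for the structure on $SL_2$ defined by $\frac12(e\otimes f-f\otimes e)$. For the entries of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, this structure gives $\{a,d\}=bc=ad-1$, which is our bracket.

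It remains to show that twisted class functions commute. Such a function $\psi$ satisfies $x^R\psi=(\sigma x)^L\psi$ for all $x\in\operatorname{Lie}\widetilde G$. As $\mathbf r$ is $\sigma$-invariant, $\mathbf r^R$ and $\mathbf r^L$ agree on any pair of them. ∎

The trivial bundle with fibre $V(\lambda)$ has class $\chi_\lambda=\sum_\nu\dim V(\lambda)_\nu\,L_\nu$. By Corollary 4.3, there is a unique $\Theta_\lambda\in\mathcal R$ with $\iota(\Theta_\lambda)=\chi_\lambda$.

**Lemma 5.3.** *These polynomials $\Theta_\lambda$ Poisson commute.*

*Proof.* Let $M=K_T(G/B)[q^{\pm1}][[Q]]$. There are commuting $R(T)[q^{\pm1}]$-linear shift operators $\mathsf A_i$ on $M$ with $\mathsf A_iQ_j=q^{\delta_{ij}}Q_j\mathsf A_i$, which induce multiplication by $L_{\varpi_i}$ on $M/(q-1)M=QK_T(G/B)$. See [IMT, §2] and [ACT, Lemma 6], or the summary in [Ka3, §1].

Extend $\iota$ and the bracket $R(T)$-linearly. For $f\in R(T)[a_i,Q_i]$, let $\hat f$ be the operator obtained by replacing $Q^\xi a^\mu$ with $Q^\xi\mathsf A^\mu$. The commutation rule gives

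$$[\hat f,\hat g]\equiv(q-1)\widehat{\{f,g\}}\pmod{(q-1)^2}.$$

If $\iota(f)=\iota(g)=0$, then $\hat f$ and $\hat g$ map $M$ into $(q-1)M$. Their commutator then maps $M$ into $(q-1)^2M$. Hence $\iota(\{f,g\})=0$. By the Leibniz rule, the same implication holds after inverting the $a_i$.

Apply it to $\Theta_\lambda-\chi_\lambda$ and $\Theta_{\lambda'}-\chi_{\lambda'}$, where the characters are scalars in $R(T)$. We obtain $\iota(\{\Theta_\lambda,\Theta_{\lambda'}\})=0$. Since $\iota$ is injective on $\mathbb Z[a_i^{\pm1},Q_i]$, the bracket vanishes. ∎

### 5.3. Proof of Theorem 3.2

The family $(H_\lambda)$ satisfies the conditions of Proposition 5.1, by Lemmas 3.1 and 5.2. The family $(\Theta_\lambda)$ satisfies (1) because $\star$ deforms the tensor product. It satisfies (2) by inverting the unitriangular expansion of Proposition 4.2, and (3) by Lemma 5.3. Hence $H_\lambda=\Theta_\lambda$, that is, $\iota(H_\lambda)=\chi_\lambda$.

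Under the identification of Corollary 4.3, the element $\chi_{\varpi_i}\in R(G)$ therefore acts as multiplication by $H_{\varpi_i}$. These elements generate $R(G)$, and

$$QK_T^{\rm pol}(X)=R(T)\otimes_{R(G)}K_G(X)[Q_i\mid i\notin J].$$

This is the stated presentation. ∎

## 6. The proof of the quantum $K$-theoretic Whitney relations

From now on $G$ is of type $B$, $C$ or $D$. We omit $\iota$, $\Pi_J$ and $\star$ when no confusion can arise.

### 6.1. The characteristic polynomial

For $0\le k\le n'$ put

$$
F_k(y)=\sum_{K\subset[1,k]}y^{|K|}m_{\varepsilon_K},\qquad E_k(y)=\sum_{K\subset[1,k]}y^{|K|}m_{-\varepsilon_K}.
$$

Put also $F_k^*=y^kF_k(1/y)$ and $E_k^*=y^kE_k(1/y)$. By Lemma 4.4, on $G/B$ we have $F_k=\lambda_y(\mathcal S_k)$, and in type $C$ also $E_k=\lambda_y(\mathcal S_k^\vee)$.

If $k\in K\subset[1,k]$, then $m_{\varepsilon_K}=a_km_{-\varepsilon_{[1,k]\setminus K}}$. This identity and its counterpart with $a,d$ exchanged give the Szegő recursion

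$$
F_k=F_{k-1}+ya_kE_{k-1}^*,\qquad E_k=E_{k-1}+yd_kF_{k-1}^*.
\tag{6.1}
$$

Consequently,

$$
E_k^*=yE_{k-1}^*+d_kF_{k-1},\qquad a_kE_k^*=F_k-Q_kF_{k-1}.
\tag{6.2}
$$

We drop the subscript when $k=n'$.

**Proposition 6.1.** *In $QK_T(G/B)[y]$, and hence in every $QK_T(G/P_J)[y]$, the following hold.*

*Type $C$:*
$$(1-y^2)\lambda_y(V)=FE-y^2F^*E^*.$$

*Type $B$:*
$$\lambda_y(V)=(1+y)\big((1-Q_ny)FE+y(y-Q_n)F^*E^*+ya_n^2EE^*+yd_n^2FF^*\big).$$

*Type $D$, with $u(y)=1+(a_{n-1}d_n+a_nd_{n-1})y+(1-Q_{n-1}-Q_n)y^2$:*
$$
\begin{aligned}
\lambda_y(V)={}&u(y)FE+y^4u(1/y)F^*E^*+y(a_{n-1}+ya_n)(a_n+ya_{n-1})EE^*\\
&+y(d_{n-1}+yd_n)(d_n+yd_{n-1})FF^*.
\end{aligned}
$$

*Proof.* Take $\tilde\imath=i$, put $g=\phi_1(g_1)\cdots\phi_n(g_n)$, and work in the vector representation of $\widetilde G$. In types $C$, $B$, $D$ consider, respectively, the twisted class functions

$$\det(1+yg\sigma),\qquad\det(1+yg\,\sigma(g)),\qquad\det(1+yg).$$

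Their restrictions to $\widetilde T$ are $(1-y^2)\lambda_y(V)$, $\lambda_y(V)/(1+y)$ and $\lambda_y(V)$. By §2.3 and Theorem 3.2, it suffices to compute these determinants.

For a scalar $s$ and a square matrix $U$, the Schur complement of the upper left entry gives

$$
\det\big(1+y(s\oplus 1)(g_k\oplus1)(1\oplus U)\big)=(1+ysa_k)\det\big(1+y(s'\oplus1)U\big),\qquad s'=\frac{d_k+ys}{1+ysa_k}.
$$

Here the matrix on the left has one more row than $U$. If $s=E_{k-1}^*/F_{k-1}$, then (6.1) and (6.2) give $1+ysa_k=F_k/F_{k-1}$ and $s'=E_k^*/F_k$.

Starting from $s=1$, we can thus eliminate the first $n'$ basis vectors. This produces a factor $F$ and the scalar $s_+=E^*/F$. On the last basis vectors, read backwards, the roles of $a_k$ and $d_k$ are exchanged. Eliminating $n'$ of them produces a factor $E$ and the scalar $s_-=F^*/E$.

In type $C$, $\sigma$ exchanges the two remaining basis vectors. The determinant is $FE(1-y^2s_+s_-)$.

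In type $B$, rotate the product cyclically between the two eliminations. The determinant is

$$
FE\det\big(1+y\operatorname{diag}(1,s_-)\,g_n\operatorname{diag}(s_+,1)\,g_n\big).
$$

The product of four matrices here has trace $s_+a_n^2+s_-d_n^2-Q_n(1+s_+s_-)$ and determinant $s_+s_-$.

In type $D$, the determinant is $FE\det\big(1+y\operatorname{diag}(s_+,1,1,s_-)(g_{n-1}\otimes g_n)\big)$. We expand it in the principal minors of $g_{n-1}\otimes g_n$, which are as follows.

- The diagonal entries are $a_{n-1}a_n,\ d_{n-1}a_n,\ a_{n-1}d_n,\ d_{n-1}d_n$.
- The minors on $\{1,2\},\{1,3\},\{2,4\},\{3,4\}$ are $a_n^2,\ a_{n-1}^2,\ d_{n-1}^2,\ d_n^2$.
- The minors on $\{1,4\}$ and $\{2,3\}$ both equal $1-Q_{n-1}-Q_n$.
- The minor omitting $i$ is the $(5-i)$-th diagonal entry, and the full determinant is $1$.

Substituting for $s_\pm$ gives the three formulas. ∎

**Remark 6.2.** In type $C$, put $C_k=F_kE_k-y^2F_k^*E_k^*$. By (6.1), $F_kE_k-F_k^*E_k^*=Q_kC_{k-1}$. Iterating this identity turns Proposition 6.1 into

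$$
\lambda_y(V)=F_nE_n+y^2\sum_{p=1}^nQ_p\cdots Q_n\,F_{p-1}^*E_{p-1}^*.
$$

By (6.2) and its counterpart, $(1-Q_k)F_k^*E_k^*=(F_k-Q_kF_{k-1})(E_k-Q_kE_{k-1})$. So this is the third relation of [Ko, Theorem 1]. The first two relations there are (6.1), rewritten by means of the same identities.

**Remark 6.3.** Suppose that a spin node $s$ is not in $J$, which is the case $r\le2$. Then $a_s$ is invertible in $QK_T(X)$. The weights $\varpi_s-\varepsilon_K$ with $K\subset[1,n']$ are minuscule, so

$$a_s\star E=\pi_*\big(L_{\varpi_s}\cdot\lambda_y(\mathcal S_{n'}^\vee)\big),\qquad F=\pi_*\lambda_y(\mathcal S_{n'}).$$

For every spin node $j$ we also have $a_j=\pi_*L_{\varpi_j}$ and $d_j=\pi_*L_{-\varpi_j}$. Thus Proposition 6.1 is already a relation among classes of homogeneous bundles in this case.

### 6.2. Proof of Theorem 3.4

In $QK_T(X)$ we have $a_j=0$ and $Q_j=1$ for $j\in J$. By (6.1), $F_j=\lambda_y(\mathcal S_{k_s})$, where $k_s$ is the largest step not exceeding $j$.

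(1) Iterating (6.2) and using (6.1), we get

$$
F_l=F_k+a_l\Big(y^{l-k}E_k^*+F_k\sum_{k<j<l}d_jy^{l-j}\Big).
$$

For $K\subset[k+1,l]$, the monomial $m_{\varepsilon_K}$ vanishes unless $K$ is empty or of the form $[j+1,l]$. So Lemma 4.4 gives

$$
\lambda_y(\mathcal S_l/\mathcal S_k)=1+a_l\sum_{k\le j<l}d_jy^{l-j}.
$$

Hence $F_k\,\lambda_y(\mathcal S_l/\mathcal S_k)-F_l=y^{l-k}a_l(d_kF_k-E_k^*)$. By (6.2), $a_k(d_kF_k-E_k^*)=-Q_k(F_k-F_h)$. Since $a_l/a_k=\det(\mathcal S_l/\mathcal S_k)/(1-Q_k)$, we obtain (1.2).

(2) Now $k=k_m$, and all nodes after $k$ lie in $J$. Proposition 6.1 becomes

$$
\lambda_y(V)=\kappa(y)F(y)E(y)+y^N\kappa(1/y)F(1/y)E(1/y)+c(y)FF^*.
$$

Here $c(y)$ is $0$, $y(1+y)d_n^2$, or $y(d_{n-1}+yd_n)(d_n+yd_{n-1})$ in types $C$, $B$, $D$, respectively.

Put $D(y)=1+a_k\sum_{j=1}^{n'-k}d_{k+j}y^j$. We have $F=F_k$, and (6.1) and (6.2) give

$$y^{-k}a_kE(y)=F_k(1/y)D(y)-Q_kF_h(1/y).$$

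Substituting, we obtain

$$
F_k(y)F_k(1/y)\Lambda(y)=y^{-k}a_k\lambda_y(V)+Q_k\big(\kappa(y)F_k(y)F_h(1/y)+y^r\kappa(1/y)F_k(1/y)F_h(y)\big),
\tag{6.3}
$$

where

$$
\Lambda(y)=\kappa(y)D(y)+y^r\kappa(1/y)D(1/y)+y^{n'-k}a_kc(y).
\tag{6.4}
$$

It remains to identify $\Lambda(y)$. Put $\mathcal M=\mathcal S_k^\perp/\mathcal S_k$. In type $C$, Lemma 4.4 and the Borel–Weil theorem for $Sp_r$ give

$$a_kd_{k+j}=\pi_*L_{-\varepsilon_{[k+1,k+j]}}=[\wedge^j\mathcal M]-[\wedge^{j-2}\mathcal M]\qquad(1\le j\le r/2).$$

Since $\wedge^j\mathcal M\cong\wedge^{r-j}\mathcal M$, it follows that $D(y)-y^{r+2}D(1/y)=(1-y^2)\lambda_y(\mathcal M)$. Thus $\Lambda(y)=\lambda_y(\mathcal M)$. The orthogonal case is the following proposition, proved in Appendix A. ∎

**Proposition 6.4.** *In types $B$ and $D$, we have $\Lambda(y)=\lambda_y(\mathcal M)-Q_k(y^2+y^{r-2})$.*

## 7. The proof of the Whitney-type presentation

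*Proof of Theorem 3.5.* The map is well defined by Theorem 3.4. We first show that it is an isomorphism modulo the $Q_i$.

At $Q=0$, relation (1.2) eliminates the variables for $\lambda_y(\mathcal S_{k_s})$ with $s\ge2$. Relation (1.3) forces the variable $\det\mathcal S_{k_m}$ to be a unit. Indeed, modulo a maximal ideal containing it, a product of three nonzero Laurent polynomials would vanish. Dividing by this unit turns (1.3) into

$$\lambda_y(\mathcal S_{k_m})\lambda_y(\mathcal M)\lambda_y(\mathcal S_{k_m}^\vee)=\lambda_y(V).$$

The remaining variables, with the determinants inverted, freely generate the representation ring of the Levi subgroup $GL_{k_1}\times\dots\times GL_{k_m-k_{m-1}}\times Sp_r$. The classes $\wedge^jV$ generate $R(G)$. So the quotient at $Q=0$ is $R(T)\otimes_{R(G)}R(P_J)=K_T(X)$.

We finish as in [G2]. The ring $R^{\mathsf W}[[Q]]/I_Q^{\mathsf W}$ is Noetherian and $(Q)$-adically complete. Lifts of an $R(T)$-basis of $K_T(X)$ therefore generate it over $R(T)[[Q]]$. Their images form an $R(T)[[Q]]$-basis of $QK_T(X)$, so the map is bijective. ∎

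## Appendix A. Proof of Proposition 6.4

Let $G$ be of type $B_n$ $(n\ge3)$ or $D_n$ $(n\ge4)$. We write coweights in coordinates as $\eta=(\eta_1,\dots,\eta_n)$, and put $\mathbf 1_p=(1^p,0^{n-p})$.

### A.1. A filtration

We use a $K$-theoretic form of a filtration of Leung and Li [LL]. Set

$$
\deg_i(Q^\xi[\mathcal O^w])=\langle\alpha_i,\xi\rangle+\begin{cases}1&\text{if }ws_i<w,\\0&\text{otherwise.}\end{cases}
$$

For a general class, take the supremum over its terms. A class in $K_T(G/B)$ has $\deg_i\le0$ exactly when it is pulled back from $G/P_{\{i\}}$.

The $K$-theoretic Peterson isomorphism, conjectured in [LLMS] and proved in [Ka1, Corollary C], embeds the equivariant $K$-homology ring of the affine Grassmannian in $QK_T^{\rm pol}(G/B)[Q_i^{-1}]$. The Schubert class of a minimal coset representative $wt_\xi$ goes to $Q^\xi[\mathcal O^w]$. Minimality means that $\deg_i\le0$ for all $i$. So these elements span a subring.

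In our types $\langle\alpha_i,Q^\vee\rangle=\mathbb Z$. Hence any basis element can be multiplied by a Laurent monomial in $Q$ so that $\deg_i=0$ and $\deg_j\le0$ for all $j$. It follows that

$$\deg_i(Z\star Z')\le\deg_iZ+\deg_iZ'.$$

For $1\le p\le n$ put $b_p=m_{-\varepsilon_{[1,p]}}$, except that $b_n=d_n^2-Q_nd_{n-1}$ in type $B$.

**Lemma A.1.** *We have $\deg_ia_j\le\delta_{ij}$, $\deg_id_j\le\delta_{ij}$, and $\deg_ib_p\le\langle\alpha_i,\mathbf 1_p\rangle$.*

*Proof.* The first bound is clear. Let $i\ne j$, and write $a_j\star L_{-\varpi_j}=1-Y$. Then $Y\in(Q)$ and $\deg_iY\le0$. The geometric series gives $\deg_ia_j^{-1}\le0$, and hence $\deg_id_j\le0$.

For a spin node $j$ we have $d_j=L_{-\varpi_j}$. For $j\le n'$ we have $d_j=a_n^{-1}\star L_{\varpi_n-\varpi_j}$, because this weight is minuscule. In both cases $\deg_jd_j\le1$.

These bounds imply the last one, except for $\deg_nb_n$ in type $B$. In that case

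$$a_{n-1}b_n=d_n(a_n+a_{n-1}d_n)-1+Q_{n-1}Q_n .$$

The class $a_n+a_{n-1}d_n=L_{\varpi_n}+L_{s_n\varpi_n}$ has $\deg_n\le0$, and $\deg_n(Q_{n-1}Q_n)=1$. So $\deg_nb_n\le1$. ∎

### A.2. The quantum correction

Recall that $k=k_m\le n'$. Let $\theta:G/B\to G/P_{\{k\}}$ be the projection, and put $Y_j=\pi_*\theta^*\theta_*[\wedge^j\mathcal S_k^\vee]$ for $0\le j\le k$. Then $Y_0=1$. The Euler characteristic of $Y_j$ is $[\wedge^jV]$, and these characters are linearly independent.

**Lemma A.2.** *For $k<p\le n$, we have $\Pi_J(a_kb_p)\in K_T(X)+Q_k\sum_j\mathbb ZY_j$.*

*Proof.* On $G/B$ write

$$a_kb_p=\sum_\eta Q^{\mathbf 1_k+\mathbf 1_p-\eta}Z_\eta .$$

By Lemma 4.4, each $Z_\eta$ is an integer combination of classes $L_{-\varepsilon_K}$. If $Z_\eta\ne0$, then $\eta\in\mathbb Z^n$ and $\eta_1\le2$. Lemma A.1 shows that $\eta$ is dominant, and that $Z_\eta$ is pulled back from $G/P_{\{i\}}$ whenever $\langle\alpha_i,\eta\rangle=0$. So the coefficients of $Z_\eta$ are invariant under the stabilizer of $\eta$ in $W$.

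The terms with $\eta_k=2$ involve none of $Q_1,\dots,Q_k$. They map into $K_T(X)$.

Since $\Pi_{\{k\}}(a_k)=0$, we have $\sum_{j\in\mathbb Z}\theta_*Z_{\eta+j\alpha_k^\vee}=0$ for every $\eta$. Every index that occurs satisfies $2\ge\eta_k\ge\eta_{k+1}\ge0$. So the only two indices that can differ by a multiple of $\alpha_k^\vee$ are $\eta^\circ=2\cdot\mathbf 1_k$ and $\eta^\bullet=\eta^\circ-\alpha_k^\vee$.

Let $\eta\ne\eta^\bullet$ be dominant with $\eta_1\le2$ and $\eta_k\le1$. Then $\theta_*Z_\eta=0$. By §2.2, only sets $K$ with $k\notin K$ and $k+1\in K$ occur in $Z_\eta$. If $\eta_k=\eta_{k+1}$, invariance under $s_k$ forces $Z_\eta=0$. Otherwise $\eta_{k+1}=\dots=\eta_n=0$. The stabilizer then contains an element negating $\varepsilon_{k+1}$, which again forces $Z_\eta=0$.

Finally, invariance shows that $Z_{\eta^\circ}$ is an integer combination of the $[\wedge^j\mathcal S_k^\vee]$. The class $Z_{\eta^\bullet}$ is pulled back along $\theta$, so $Z_{\eta^\bullet}=-\theta^*\theta_*Z_{\eta^\circ}$. Its Novikov monomial maps to $Q_k$. ∎

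*Proof of Proposition 6.4.* In type $D$, Lemma A.2 also applies to $a_kd_{n-1}^2$, by the diagram symmetry. In type $B$ we have $a_kd_n^2=a_kb_n+a_kd_{n-1}$ on $X$, and the last term is $a_kb_{n-1}$ or $1-Q_k$. So (6.4) gives

$$
\Lambda(y)=\Lambda_0(y)+Q_k\sum_jc_j(y)Y_j,\qquad\Lambda_0\in K_T(X)[y],\quad c_j\in\mathbb Z[y].
$$

Setting the Novikov variables of $X$ to zero in (6.3) shows that $\Lambda_0=\lambda_y(\mathcal M)$.

For $0<j<r$, the class $[\wedge^j\mathcal M]$ is a sum of classes $\pi_*L_\mu$ with $\mu_k=1$, by the Borel–Weil theorem for $SO_r$. Hence $\lambda_y(\mathcal M)$ has Euler characteristic $1+y^r$.

Now take Euler characteristics and set all $Q_i=1$. By Theorem 2.1 for $J=I$, this kills every multiple of $a_k$ in (6.4). We obtain

$$
1-y^2-y^{r-2}+y^r=1+y^r+\sum_jc_j(y)[\wedge^jV].
$$

Therefore $c_0=-(y^2+y^{r-2})$, and $c_j=0$ for $j>0$. ∎
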